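\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\uHom}{\underline{\operatorname{Hom}}}
\newcommand{\uExt}{\underline{\operatorname{Ext}}}
\newcommand{\coH}{\operatorname{H}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\TR}{\operatorname{TR}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\Kdim}{\operatorname{Kdim}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\Proj}{\text{-}\mathrm{Proj}}
\newcommand{\Qgr}{\text{-}\mathrm{Qgr}}
\newcommand{\qgr}{\text{-}\mathrm{qgr}}
\newcommand{\Knum}{K_{\mathrm{num}}}
\newcommand{\Lt}{\otimes^{\mathbf L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
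\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\makeatletter
\let\c@equation\c@theorem
\makeatother

\begin{document}
\title[The Hilbert--Serre theorem]{The Hilbert--Serre Theorem in Noncommutative Projective Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{noetherian graded ring, Hilbert series, Gelfand--Kirillov dimension, noncommutative projective geometry, Hochschild homology}
\subjclass[2020]{Primary 16P90, 16S38; Secondary 14A22, 16E40}

\begin{abstract}
Let $A$ be a noetherian connected graded algebra over any field which satisfies $\chi$ and has finite cohomological dimension; for example, $A$ may be any noetherian Artin--Schelter Gorenstein algebra. We prove that every finitely generated graded $A$-module has a rational Hilbert series and finite integer GK-dimension. We also show that the numerical Grothendieck group of $A\Proj$ has finite rank, and that the polarization acts on it quasi-unipotently. In characteristic zero, rationality is proved without $\chi$, in particular for every noetherian connected graded algebra with a dualizing complex.
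\end{abstract}
\maketitle

\section{Introduction}
Dimension, degree and genus in projective geometry all come from the theorem of Hilbert and Serre that a finitely generated graded module has a rational Hilbert series. For noncommutative noetherian graded algebras this theorem has been missing. Even under the standard hypotheses of Artin and Zhang \cite{AZ}, it has not been known whether the Gelfand--Kirillov (GK) dimension must be finite. We prove the theorem under exactly those hypotheses.

\begin{theorem}[Theorem~\ref{main redux}]\label{main}
Let $A$ be a left noetherian connected graded algebra over a field $k$. Assume that $A$ satisfies $\chi$ on the left and that $\cd(A\Proj)<\infty$. Then there are integers $e,r\geq 1$ such that the following hold for every finitely generated graded left $A$-module $M$:
\begin{enumerate}
\item the Hilbert series $h_M(t)$ lies in $(1-t^e)^{-r}\,\mb Z[t,t^{-1}]$;
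\item if $M\neq 0$, then $\GK M$ is an integer and $\Kdim M\leq\GK M\leq r$; and
\item the function $P_M(n)=\sum_i(-1)^i\dim_k\coH^i(\pi M(n))$ is a quasi-polynomial on all of $\mb Z$, and equals $\dim_k M_n$ for $n\gg0$.
\end{enumerate}
Moreover,
\begin{enumerate}
\item[(4)] the Hochschild homology groups of $A\Proj$ are finite dimensional, and its numerical Grothendieck group is a free abelian group of finite rank on which the polarization acts quasi-unipotently.
\end{enumerate}
\end{theorem}

\noindent We now explain the terms used here, compare the theorem with earlier work, and outline the proof. General background may be found in \cite{SV}.

An algebra $A=\bigoplus_{n\geq0}A_n$ is \emph{connected graded} if $A_0=k$. A graded module $M$ is \emph{finitely graded} if all $M_n$ are finite dimensional, and its \emph{Hilbert series} is then $h_M(t)=\sum_n(\dim_kM_n)t^n$. The closest general result is due to Stephenson and Zhang \cite{SZ}: if $A$ is left or right noetherian, then the function $f(n)=\dim_kA_n$ is \emph{subexponential}, meaning that $\limsup_{n\to\infty}|f(n)|^{1/n}\leq1$. They deduced that $\GK A<\infty$ when $A$ also has finite global dimension, since a finite free resolution of $k$ then makes $h_A(t)$ rational. Rationality is also known for algebras with enough normal elements, which include the noetherian PI algebras; see \cite{JZ}. These arguments adapt the two classical proofs, by syzygies and by hyperplane sections. An algebra as in Theorem~\ref{main} need have neither finite global dimension nor normal elements of positive degree.

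A graded left module is \emph{torsion} if each of its elements is killed by some $A_{\geq n}$. Let $A\Qgr$ be the quotient of the category of graded left modules by the torsion modules, let $\pi$ be the quotient functor, and put $\mc A=\pi A$. The pair $A\Proj=(A\Qgr,\mc A)$ is the noncommutative projective scheme of $A$. Its \emph{polarization} is induced by the shift $M\mapsto M(1)$, where $M(n)_j=M_{n+j}$. One sets $\coH^i(\mc M)=\Ext^i_{A\Qgr}(\mc A,\mc M)$, and the \emph{cohomological dimension} $\cd(A\Proj)$ is the supremum of the $i$ for which this functor is nonzero. Finally, $A$ satisfies $\chi$ on the left if $\uExt^i_A(k,M)=\bigoplus_n\Ext^i_A(k,M(n))$ is finite dimensional for all $i$ and all finitely generated $M$.

By Van den Bergh's theorem \cite[Theorem 6.3]{VdB}, a noetherian algebra satisfies our hypotheses on both sides precisely when it has a balanced dualizing complex. Thus Theorem~\ref{main} applies to all such algebras, and in particular to all noetherian Artin--Schelter Gorenstein algebras. For the latter we also obtain Stanley's functional equation (Corollary~\ref{gorenstein}), which J{\o}rgensen and Zhang \cite{JZ} had proved under a rationality assumption.

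Part (4) is a noncommutative form of the finiteness of the Picard number. Call a complex over $A\Qgr$ \emph{perfect} if it lies in the thick subcategory of the derived category generated by the $\mc A(n)$. Let $A\qgr$ be the category of noetherian objects of $A\Qgr$. The \emph{numerical Grothendieck group} $\Knum(A)$ is the quotient of $K_0(A\qgr)$ by the common kernel of the functionals
\[
\langle\mc E,-\rangle=\sum_i(-1)^i\dim_k\Ext^i_{A\Qgr}(\mc E,-),\qquad \mc E\text{ perfect}.
\]
For twisted homogeneous coordinate rings, Artin and Van den Bergh \cite{AV} and Keeler \cite{Ke} controlled growth through a quasi-unipotent action on the N\'eron--Severi group; part (4) provides a substitute for that group in general. Finite generation of numerical Grothendieck groups was known for smooth proper dg categories; see \cite{Ta}, where topological Hochschild homology is used for this purpose. Our schemes need not be smooth.

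Rogalski's idealizer rings \cite{Ro} show that $\chi$ can fail on both sides while $A\Qgr$ is the category of quasi-coherent sheaves on a projective space. This suggests asking how much of Theorem~\ref{main} really depends on $\chi$. In characteristic zero we have the following answer.

\begin{theorem}[Theorem~\ref{char zero}]\label{second}
Let $A$ be a noetherian connected graded algebra over a field of characteristic zero. Assume one of the following:
\begin{enumerate}
\item[(a)] $\cd(A\Proj)<\infty$, and $\dim_k\coH^i(\mc A(n))<\infty$ for all $i$ and $n$; or
\item[(b)] $A$ has a dualizing complex, not necessarily balanced; for example, $A$ has finite injective dimension on both sides.
\end{enumerate}
Then parts (1) and (2) of Theorem~\ref{main} hold for all finitely generated graded right $A$-modules, and in particular for $A$ itself.
\end{theorem}

The idea of both proofs is to regard $\dim_kM_n$ as the trace of an identity map. We form the Hochschild homology of $A$ with coefficients in a complex computing $\bigoplus_n\coH^*(\mc A(n))$, after multiplying the left action of $A_j$ by $t^j$. In internal degree zero, each homology group is a finitely generated $k[t]$-module, and everything vanishes at $t=0$. By Nakayama's lemma, the class of the identity is killed by a nonzero polynomial, and taking traces turns this polynomial into a denominator for Hilbert series. The step using Nakayama's lemma is similar to Milnor's argument for infinite cyclic coverings \cite{Mi}.

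Sections~\ref{traces} and \ref{no chi} prove Theorem~\ref{second} by ordinary homological algebra. In characteristic $p$ a trace determines a dimension only modulo $p$. To treat all fields, we interpret the construction in terms of a dg category in \S\ref{hochschild}, and use traces with values in Witt vectors in \S\ref{euler}.

\section{Hilbert series as traces}\label{traces}
In this section we give a criterion for all finitely generated modules to have Hilbert series with a common denominator.

Throughout the paper $A$ is a left noetherian connected graded $k$-algebra, and ``noetherian'' alone means left and right noetherian. All modules and bimodules are $\mb Z$-graded, and bimodules are modules over $A^e=A\otimes_kA^{op}$. Complexes are indexed cohomologically, with $\coH_i=\coH^{-i}$. A subscript on a module or complex refers to the internal grading.

Let $\tau L$ be the torsion submodule of a left module $L$. Its derived functors are
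\[
R^i\tau(L)=\varinjlim_n\uExt^i_A(A/A_{\geq n},L).
\]
We use the following standard facts \cite[\S7]{AZ}. The injective hull of a torsion module is torsion, so every injective module is the direct sum of a torsion injective and a torsionfree injective. If $I$ is a torsionfree injective, then $\pi I$ is injective and $\Hom_A(L,I)=\Hom_{A\Qgr}(\pi L,\pi I)$ for all $L$. Since $A^e$ is free over $A$, an injective bimodule is injective as a left module. Thus $R\tau$ is defined on bounded below complexes of bimodules, and commutes with forgetting the right action.

Let $t$ be an indeterminate of internal degree zero. For a bimodule $Y$, let $\widetilde Y$ be $Y\otimes_kk[t]$ with the usual right action and with the twisted left action
\[
a*y=t^jay\qquad(a\in A_j).
\]
Choose a free resolution $B\to A$ over $A^e$. For a complex $Y$ of bimodules, define
\[
C(Y)=(\widetilde Y\otimes_{A^e}B)_0,\qquad \mb H_i(Y)=\coH_i(C(Y)),
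\]
where the total complex is formed with direct sums. The $k[t]$-modules $\mb H_i(Y)$ do not depend on $B$. They are functors on the derived category of bimodules, and they take distinguished triangles to long exact sequences. When $Y$ is a single bimodule,
\begin{equation}\label{H0}
\mb H_0(Y)=Y_0[t]\big/\big\langle\, t^jay-ya \;:\; a\in A_j,\ y\in Y_{-j},\ j\geq 0\,\big\rangle .
\end{equation}
In particular, $\mb H_0(A)=k[t]$.

\begin{lemma}\label{finite}
Let $Y$ be a complex of bimodules whose cohomology modules are finitely graded and almost all zero.
\begin{enumerate}
\item Each $\mb H_i(Y)$ is a finitely generated $k[t]$-module.
\item There is a long exact sequence
\[
\cdots\to\mb H_i(Y)\xrightarrow{\ t\ }\mb H_i(Y)\to\coH_i(Y\Lt_Ak)_0\to\mb H_{i-1}(Y)\to\cdots.
\]
\item If $\coH_i(Y\Lt_Ak)_0=0$, then $\mb H_i(Y)$ is killed by some $q\in k[t]$ with $q(0)=1$. In particular, it is finite dimensional over $k$.
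\end{enumerate}
\end{lemma}
\begin{proof}
Take $B$ to be the minimal free resolution. Since $B\to A$ is a homotopy equivalence of complexes of right modules, $B\otimes_Ak$ is a free resolution of the left module $k$. It is minimal because $k\otimes_AB\otimes_Ak$ has zero differential. As $A$ is left noetherian, each term of $B$ therefore has finite rank.

(1) By truncation and the long exact sequence, we may assume that $Y$ is a single finitely graded bimodule. Then each term of $C(Y)$ is a finite direct sum of modules $Y_j[t]$, and so is finitely generated over $k[t]$.

(2) The complex $\widetilde Y/t\widetilde Y$ is $Y$ with its given right action and with $A_{\geq1}$ acting as zero on the left. Hence $C(Y)/tC(Y)=(Y\otimes_AB\otimes_Ak)_0$. Since $t$ acts injectively on $C(Y)$, the sequence follows.

(3) By (2) we have $t\,\mb H_i(Y)=\mb H_i(Y)$. Now apply (1) and Nakayama's lemma.
\end{proof}

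Next we construct the bimodule on which we will take traces. Fix a finitely generated right module $M$. For a graded vector space $V$, put
\[
\Phi(V)=\uHom_k(V,M)/\{\text{maps of finite rank}\},
\]
and let $E=\Phi(M)$. We write endomorphisms of $M$ on the right. Then $E$ is a graded algebra, and the action on $M$ gives a homomorphism $A\to E$ which makes $E$ a bimodule.

\begin{lemma}\label{saturated}
Assume that $A$ is noetherian. Let $\Gamma$ be a complex of bimodules whose cohomology modules are torsion on the left and almost all zero. Then every morphism $\Gamma\to E$ in the derived category of bimodules is zero.
\end{lemma}
\begin{proof}
The functor $\Phi$ is additive, so it is exact on graded vector spaces, and it kills those of finite dimension. For a free left module $F$ of finite rank, adjunction gives a natural isomorphism $\uHom_A(F,E)\cong\Phi(M\otimes_AF)$. Applying this to the minimal resolution of $k$, we find
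\[
\uExt^i_A(k,E)\cong\Phi(\Tor_i^A(M,k))=0\qquad\text{for all }i,
\]
because $\Tor_i^A(M,k)$ is finite dimensional when $A$ is right noetherian. It follows that $\uExt^i_A(A/A_{\geq n},E)=0$ for all $i$ and $n$, so $R\tau(E)=0$. On the other hand, $R\tau(\Gamma)\to\Gamma$ is an isomorphism. By naturality, any morphism $\Gamma\to E$ factors through $R\tau(E)$.
\end{proof}

\begin{proposition}\label{criterion}
Assume that $A$ is noetherian. Suppose that there is a distinguished triangle $\Gamma\to A\to Y\to\Gamma[1]$ of complexes of bimodules such that
\begin{enumerate}
\item the cohomology modules of $Y$ are finitely graded and almost all zero;
\item the cohomology modules of $\Gamma$ are torsion on the left; and
\item $\coH^0(Y\Lt_Ak)_0=0$.
\end{enumerate}
Then there is $q\in k[t]$ with $q(0)=1$ such that, for every finitely generated right module $M$, the product $q(t)h_M(t)$, computed in $k((t))$, lies in $k[t,t^{-1}]$.
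\end{proposition}
\begin{proof}
By Lemma~\ref{finite}(3), choose $q$ with $q(0)=1$ and $q\,\mb H_0(Y)=0$. Then $q\in k[t]=\mb H_0(A)$ lies in the image of $\mb H_0(\Gamma)$. Given $M$, the composite $\Gamma\to A\to E$ is zero by Lemma~\ref{saturated}. Thus $q$ kills the class of $1$ in $\mb H_0(E)$.

Define a $k[t]$-linear map
\[
\theta\colon E_0[t]\to k((t))/k[t,t^{-1}],\qquad \theta(\phi)=\sum_n\tr(\phi|_{M_n})\,t^n\quad(\phi\in E_0).
\]
This is well defined, since a degree zero map of finite rank vanishes on almost all $M_n$. Let $a\in A_j$, and let $\phi$ be an endomorphism of degree $-j$. Then $a\phi|_{M_n}$ and $\phi a|_{M_{n+j}}$ are the two composites of one pair of maps between $M_n$ and $M_{n+j}$, so their traces agree. Hence $\theta(\phi a)=t^j\theta(a\phi)$, and $\theta$ factors through $\mb H_0(E)$ by \eqref{H0}. Since $\theta(1)$ is the class of $h_M(t)$, the result follows.
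\end{proof}

\section{Rationality without the $\chi$ conditions}\label{no chi}
We now give two constructions of the triangle required by Proposition~\ref{criterion}. The first works under the following hypothesis.

\begin{hypothesis}\label{proper}
Let $A$ be a left noetherian connected graded $k$-algebra, and let $d\geq0$ be an integer with $\cd(A\Proj)\leq d$. Assume that $\dim_k\coH^i(\mc A(n))<\infty$ for all $i$ and $n$.
\end{hypothesis}

Let $A\to J$ be an injective resolution in the category of bimodules, and put $N=J/\tau J$. This is a complex of bimodules with a map $A\to N$, and its terms are torsionfree injective left modules. The next lemma is standard; compare \cite[\S5]{VdB} and \cite[\S4]{BV}.

\begin{lemma}\label{N}
Assume Hypothesis~\ref{proper}.
\begin{enumerate}
\item The cone of $A\to N$ has torsion cohomology on the left, and $\coH^i(N)_n=\coH^i(\mc A(n))$. Thus $\coH^i(N)$ is finitely graded, and is zero unless $0\leq i\leq d$.
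\item $N\Lt_AL=0$ for every complex $L$ of left modules whose cohomology modules are torsion and almost all zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This holds because $\pi N=\pi J$ is an injective resolution of $\mc A$.

(2) Let $P$ be a bounded complex of free left modules of finite rank. Then $N\otimes_AP$ is a bounded below complex of torsionfree injectives. By induction on the length of $P$, the map $\pi P\to\pi(N\otimes_AP)$ is a quasi-isomorphism. Therefore
\[
\coH^i(N\otimes_AP)_n=\Ext^i_{A\Qgr}(\mc A,\pi P(n)).
\]
Let $F$ be the minimal free resolution of $k$, and for $m\geq1$ take $P$ to be the subcomplex $F^{-m}\to\dots\to F^0$. Since $\pi k=0$, the complex $\pi P$ has cohomology only in degree $-m$. Hence $\coH^i(N\otimes_AP)=0$ for $i>d-m$. Taking the union over $m$ shows that $N\otimes_AF$ is acyclic. This proves the claim for $L=k$. The general case follows by shifts, extensions, direct limits and truncation.
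\end{proof}

For the second construction, let $A$ be noetherian. A \emph{dualizing complex} is a bounded complex $R$ of bimodules which has finitely generated cohomology and finite injective dimension on each side, and for which the natural maps
\[
A\to R\uHom_A(R,R),\qquad A\to R\uHom_{A^{op}}(R,R)
\]
are isomorphisms in the derived category of bimodules. The functors $D=R\uHom_A(-,R)$ and $D^\circ=R\uHom_{A^{op}}(-,R)$ are then inverse dualities between the derived categories of left and of right modules with bounded, finitely generated cohomology \cite[\S3]{Ye}. If $A$ has finite injective dimension on both sides, then $R=A$ is a dualizing complex.

\begin{lemma}\label{dualizing}
Let $A$ be noetherian with a dualizing complex $R$. Then for $n\gg0$ the triangle
\[
D(R/R_{\geq n})\to D(R)\cong A\to D(R_{\geq n})\to D(R/R_{\geq n})[1]
\]
satisfies the conditions of Proposition~\ref{criterion}.
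\end{lemma}
\begin{proof}
The truncation $R_{\geq n}$ in the internal degree is a subcomplex of bimodules, with cohomology $\coH^i(R)_{\geq n}$. Thus $Y=D(R_{\geq n})$ has bounded cohomology which is finitely generated on the right. This gives condition (1).

The total cohomology of $R/R_{\geq n}$ is finite dimensional. So $D(R/R_{\geq n})$ is a finite iterated extension of shifts of $D(k)$, where $k$ is the trivial bimodule. The left action on $\coH^i(D(k))=\uExt^i_A(k,R)$ is induced by the right action on $k$, so $A_{\geq1}$ acts as zero. This gives condition (2).

Finally, the dual of the vector space $\coH^0(Y\Lt_Ak)_0$ is
\[
\Hom(Y,k)\cong\Hom(D^\circ k,R_{\geq n}),
\]
where these are the groups of degree-preserving morphisms in the derived categories of right and left modules respectively. Represent $D^\circ k$ by a bounded above complex $P$ of free modules of finite rank. Only finitely many terms $R^i$ are nonzero, and for $n\gg0$ the corresponding terms $P^i$ are generated in degrees less than $n$. For such $n$, every chain map $P\to R_{\geq n}$ is zero. This gives condition (3).
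\end{proof}

The passage from Hilbert series to dimensions is well known, and we include it for completeness. Here $\Kdim$ is the Krull dimension of Gabriel and Rentschler.

\begin{lemma}\label{dimension}
Suppose that $(1-t^e)^rh_M(t)\in\mb Z[t,t^{-1}]$ for every finitely generated left module $M$. If $M\neq0$, then $\GK M$ is the order of the pole of $h_M(t)$ at $t=1$, and $\Kdim M\leq\GK M\leq r$.
\end{lemma}
\begin{proof}
On each residue class modulo $e$, the function $\dim_kM_n$ is eventually a polynomial of degree less than $r$ with nonnegative values. Let $g-1$ be the largest degree which occurs, with $g=0$ if $M$ is finite dimensional. Then $\sum_{j\leq n}\dim_kM_j$ grows like $n^g$, so $\GK M=g$ \cite[Chapter 6]{KL}. Moreover, $(1-t^e)^gh_M(t)\in\mb Z[t,t^{-1}]$, and its value $\mu$ at $t=1$ is a positive integer. Thus the pole has order $g$.

Since Hilbert series are additive, a descending chain of graded submodules of $M$ has at most $\mu$ nonzero factors of GK-dimension $g$. By induction on $g$, the lattice of graded submodules has Krull dimension at most $g$. The same bound holds for all submodules, because passing to the span of the highest degree components preserves strict inclusions.
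\end{proof}

\begin{theorem}\label{char zero}
Let $A$ be noetherian and let $\operatorname{char}k=0$. Assume either that Hypothesis~\ref{proper} holds or that $A$ has a dualizing complex. Then there are $e,r\geq1$ such that, for every finitely generated right module $M\neq0$,
\begin{enumerate}
\item $(1-t^e)^rh_M(t)\in\mb Z[t,t^{-1}]$; and
\item $\GK M$ is an integer and $\Kdim M\leq\GK M\leq r$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Proposition~\ref{criterion} applies, either with $Y=N$ by Lemma~\ref{N}, or by Lemma~\ref{dualizing}. Let $q$ be the resulting polynomial. Applying to its coefficients a $\mb Q$-linear map $k\to\mb Q$ which fixes $1$, we may assume that $q\in\mb Q[t]$. So $h_M(t)$ is a rational function.

By Fatou's lemma on rational series with integer coefficients, $h_M=f/g$ in lowest terms, with $f\in\mb Z[t,t^{-1}]$, $g\in\mb Z[t]$ and $g(0)=1$. Since $\dim_kM_n$ is subexponential \cite{SZ}, the reciprocals of the roots of $g$ have absolute value at most $1$. They form a Galois-stable set of nonzero algebraic integers, so they are roots of unity by Kronecker's theorem. As $g$ divides $q$, it divides $(1-t^e)^r$ for some $e$ and $r$ depending only on $q$.

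(2) Apply Lemma~\ref{dimension} to $A^{op}$.
\end{proof}

\section{Hochschild homology of noncommutative Proj}\label{hochschild}
In this section we identify the groups $\mb H_i(N)$ with the Hochschild homology of $A\Proj$. The field $k$ is again arbitrary.

Let $\mc P$ be the dg category of bounded below complexes of injectives in $A\Qgr$ which are perfect, and define $\HH_i(A\Proj)=\HH_i(\mc P)$. Hochschild homology of dg categories is taken relative to the base field; see \cite{Kel}. We will also need topological Hochschild homology $\THH$, for which we refer to \cite{BM}. Both are Morita invariant, and their homology and homotopy groups are unchanged on passing to the opposite category. As usual, we replace dg categories by small quasi-equivalent ones where necessary.

\begin{proposition}\label{HH finite}
Assume Hypothesis~\ref{proper}.
\begin{enumerate}
\item $\HH_i(\mc P)\cong\mb H_i(N)$, and this space is finite dimensional for every $i$.
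\item For every field extension $K$ of $k$, we have $\THH_i(\mc P\otimes_kK)=0$ for $i<-d$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Lambda=\uHom^\bullet_A(N,N)^{op}$ be the graded dg algebra of left module endomorphisms of $N$, acting on the right. Right multiplication gives a homomorphism $A\to\Lambda$. Restriction along $A\to N$ gives a map of complexes of bimodules
\[
\Lambda\to\uHom^\bullet_A(A,N)=N
\]
which is compatible with the maps from $A$. It is a quasi-isomorphism, because $\mc A\to\pi N$ is a quasi-isomorphism and $\pi N$ is a bounded below complex of injectives. By Lemma~\ref{N}, the functor $\Lambda\Lt_A-$ kills the cone of $A\to\Lambda$. Thus $\Lambda\to\Lambda\Lt_A\Lambda$ is a quasi-isomorphism, and hence so is its left inverse, the multiplication map
\begin{equation}\label{epi}
\Lambda\Lt_A\Lambda\to\Lambda.
\end{equation}

Let $\mc C$ be the dg category whose objects are the integers, in which the complex of morphisms from $i$ to $j$ is $\Lambda_{j-i}$ and composition is multiplication in $\Lambda$. Define $\mc Z$ in the same way from $A$, so that there is a functor $\mc Z\to\mc C$. The category $\mc C^{op}$ is the full dg subcategory of $\mc P$ on the objects $\pi N(-i)$. These objects generate $\mc P$ as a thick subcategory, so we may replace $\mc P$ by $\mc C$ in both assertions.

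By \eqref{epi}, the map $\mc C\Lt_{\mc Z}\mc C\to\mc C$ is a quasi-isomorphism of $\mc C$-bimodules. Cyclic invariance of the Hochschild complex with coefficients now gives
\begin{equation}\label{cyclic}
\HH(\mc C)\simeq\HH(\mc C;\mc C\Lt_{\mc Z}\mc C)\simeq\HH(\mc Z;\mc C\Lt_{\mc C}\mc C)\simeq\HH(\mc Z;\mc C).
\end{equation}

(1) The standard complex for $\HH(\mc Z;\mc C)$ is spanned by tensors $x\otimes a_1\otimes\dots\otimes a_m$, where $x$ is a morphism of $\mc C$, the $a_l$ are morphisms of $\mc Z$, and $xa_1\cdots a_m$ is a closed path. Such a tensor is specified by a tensor of internal degree zero in $\Lambda\otimes A^{\otimes m}$, together with the target $i\in\mb Z$ of $x$. We record this target by a factor $t^i$. The internal differential and all face maps but the last preserve the target. The last face replaces $x$ by $a_mx$, and so raises the target by $\deg a_m$. This is exactly the twist in the definition of $\widetilde\Lambda$. Taking $B$ to be the bar resolution, we have therefore identified the standard complex with $C(\Lambda)\otimes_{k[t]}k[t,t^{-1}]$. Hence
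\[
\HH_i(\mc C)\cong\mb H_i(N)\otimes_{k[t]}k[t,t^{-1}].
\]
Since $N\Lt_Ak=0$, Lemma~\ref{finite} shows that $\mb H_i(N)$ is finite dimensional and that $t$ acts bijectively on it. This proves (1).

(2) The map \eqref{epi} remains a quasi-isomorphism after extending scalars to $K$. Cyclic invariance also holds for $\THH$, by the Dennis--Waldhausen argument \cite[\S6]{BM}. So as in \eqref{cyclic} we have
\[
\THH(\mc C\otimes_kK)\simeq\THH(\mc Z\otimes_kK;\,\mc C\otimes_kK).
\]
The right side is the realization of a simplicial spectrum. Each term is a wedge of smash products of one morphism spectrum of $\mc C\otimes_kK$ with several morphism spectra of $\mc Z\otimes_kK$. The first factor has no homotopy below degree $-d$ by Lemma~\ref{N}(1), and the others are connective. Thus the realization has no homotopy below degree $-d$.
\end{proof}

\section{Euler characteristics and Witt vectors}\label{euler}
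We now show that the finiteness in Proposition~\ref{HH finite} bounds the rank of any matrix of Euler characteristics. If $V$ is a complex of vector spaces with finite dimensional total cohomology, write $\eu(V)=\sum_i(-1)^i\dim\coH^i(V)$. Let $\operatorname{perf}k$ be the dg category of such complexes over $k$; it is Morita equivalent to $k$.

We first state the facts we need in characteristic $p$. Let $K$ be a perfect field of characteristic $p$, and let $W_s=W(K)/p^s$ be its ring of Witt vectors of length $s$. For a dg category $\mc D$ over $K$ and $s\geq1$, put
\[
\TR^s_0(\mc D)=\pi_0\big(\THH(\mc D)^{G_s}\big),
\]
where $G_s$ is the cyclic group of order $p^{s-1}$, and put $\TR_0^0(\mc D)=0$.
\begin{enumerate}
\item[(T1)] $\TR^s_0(K)=W_s$, and $\TR^s_0$ is a Morita invariant functor from dg categories over $K$ to $W_s$-modules. There is a natural trace map $K_0(\mc D)\to\TR^s_0(\mc D)$, which for $\mc D=K$ is the ring homomorphism $\mb Z\to W_s$.
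\item[(T2)] There is an exact sequence of $W_s$-modules
\[
\pi_0\big(\THH(\mc D)_{hG_s}\big)\to\TR^s_0(\mc D)\to\TR^{s-1}_0(\mc D),
\]
where $W_s$ acts on the last term through the quotient $W_{s-1}$. The homotopy orbit spectral sequence
\[
\coH_i(G_s,\THH_j(\mc D))\Longrightarrow\pi_{i+j}\big(\THH(\mc D)_{hG_s}\big)
\]
is $W_s$-linear, where $W_s$ acts on the $K$-vector space $\THH_j(\mc D)$ through the iterated Frobenius $W_s\to W_1=K$. This last map is surjective.
\item[(T3)] There are exact sequences of $K$-vector spaces
\[
\THH_{j-2}(\mc D)\to\THH_j(\mc D)\to\HH_j(\mc D).
\]
\end{enumerate}
The computation of $\TR_0^s(K)$ and the fundamental cofibration sequence underlying (T2) are in \cite{HM}. For dg categories, Morita invariance and the multiplicative structure, see \cite{BM,BGT}. Statement (T3) follows from B\"okstedt periodicity, $\THH_*(K)=K[u]$ with $\deg u=2$, and the equivalence $\THH(\mc D)\otimes_{\THH(K)}K\simeq\HH(\mc D)$; see \cite{HM,AMN}. Induction along (T2) is a familiar way to prove finiteness of $\TR$, as in \cite{DM}. What we need is that it gives a bound which is linear in $s$.

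\begin{proposition}\label{rank}
Let $\mc D$ be a dg category over $k$ such that every $\HH_i(\mc D)$ is finite dimensional. If $\operatorname{char}k>0$, assume also that $\THH_i(\mc D\otimes_k\overline k)=0$ for $i\ll0$. Then there is an integer $\rho$ with the following property. For any objects $X_1,\dots,X_m$ of $\mc D$ and any dg functors $F_1,\dots,F_m\colon\mc D\to\operatorname{perf}k$, the integer matrix
\[
U=\big(\eu(F_aX_b)\big)_{a,b}
\]
has rank at most $\rho$ over $\mb Q$.
\end{proposition}
\begin{proof}
Suppose first that $\operatorname{char}k=0$. The functor $F_a$ induces a linear map $\HH_0(\mc D)\to\HH_0(\operatorname{perf}k)=k$, which sends the class of the identity of $X_b$ to $\eu(F_aX_b)$. So $U$ factors through $\HH_0(\mc D)$, and we may take $\rho=\dim_k\HH_0(\mc D)$.

Now let $\operatorname{char}k=p$. Extension of scalars changes neither $U$ nor the dimensions of the groups $\HH_i(\mc D)$, so we may assume that $k=K$ is algebraically closed. The groups $\THH_j(\mc D)$ vanish for $j\ll0$, so they are all finite dimensional by (T3) and induction on $j$. Thus
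\[
\rho=\sum_{j\leq0}\dim_K\THH_j(\mc D)
\]
is finite. Since $G_s$ is cyclic, $\coH_i(G_s,\THH_j(\mc D))$ is a subquotient of $\THH_j(\mc D)$. Its length over $W_s$ is therefore at most $\dim_K\THH_j(\mc D)$. The spectral sequence in (T2) shows that $\pi_0(\THH(\mc D)_{hG_s})$ has length at most $\rho$. By induction on $s$,
\begin{equation}\label{length}
\operatorname{length}_{W_s}\TR^s_0(\mc D)\leq s\rho\qquad\text{for all }s\geq1.
\end{equation}

After passing to a square submatrix, we may assume that $\det U\neq0$, and we must show that $m\leq\rho$. By (T1), the trace classes of the $X_b$ and the maps induced by the $F_a$ give $W_s$-linear maps
\[
W_s^m\to\TR^s_0(\mc D)\to W_s^m
\]
whose composite is multiplication by $U$. By the Smith normal form, the image of this composite has length at least $sm-v_p(\det U)$, where $v_p$ is the $p$-adic valuation. So \eqref{length} gives $sm-v_p(\det U)\leq s\rho$ for every $s$. Letting $s\to\infty$, we obtain $m\leq\rho$.
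\end{proof}

\section{Proof of the main theorem}
It remains to combine the last two sections with Serre finiteness. Suppose that $A$ satisfies $\chi$ on the left, and let $M$ be a finitely generated left module. By \cite[Proposition 3.14 and Theorem 7.4]{AZ}, all of the groups $\coH^i(\pi M(n))$ are finite dimensional, and for each $i\geq1$ we have
\begin{equation}\label{serre}
\coH^0(\pi M(n))=M_n\quad\text{and}\quad\coH^i(\pi M(n))=0\qquad\text{for }n\gg0.
\end{equation}
This is our only use of $\chi$. We restate Theorem~\ref{main} in a slightly more precise form.

\begin{theorem}\label{main redux}
Let $A$ be a left noetherian connected graded algebra over any field $k$. Assume that $A$ satisfies $\chi$ on the left and that $\cd(A\Proj)<\infty$. Then there are $e,r\geq1$ with the following properties, where $M$ is any finitely generated graded left module.
\begin{enumerate}
\item $(1-t^e)^rh_M(t)\in\mb Z[t,t^{-1}]$.
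\item If $M\neq0$, then $\GK M$ is the order of the pole of $h_M(t)$ at $t=1$, and $\Kdim M\leq\GK M\leq r$.
\item On each residue class of $\mb Z$ modulo $e$, the function $P_M(n)=\langle\mc A,\pi M(n)\rangle$ is a polynomial of degree less than $r$. It equals $\dim_kM_n$ for $n\gg0$.
\item Each $\HH_i(A\Proj)$ is finite dimensional. The group $\Knum(A)$ is free abelian of finite rank, and the automorphism $\sigma$ of it induced by the polarization satisfies $(\sigma^e-1)^r=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
We begin with (4). Hypothesis~\ref{proper} holds by Serre finiteness, so the first assertion is Proposition~\ref{HH finite}(1).

For a perfect complex $\mc E$, we claim that the function
\[
n\mapsto\sum_i\dim_k\Ext^i_{A\Qgr}(\mc E,\pi M(n))
\]
has finite values and is subexponential. For $\mc E=\mc A(j)$ this follows from Serre finiteness, the finiteness of $\cd(A\Proj)$, and the theorem of Stephenson and Zhang. The property passes to shifts, cones and direct summands, which proves the claim. In particular, the functionals $\langle\mc E,-\rangle$ on $K_0(A\qgr)$ are defined.

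If $I$ is an injective resolution of $\pi M$, then $\Hom^\bullet(-,I)$ is thus a dg functor $\mc P^{op}\to\operatorname{perf}k$. Its value on $\mc E$ has Euler characteristic $\langle\mc E,\pi M\rangle$. By Propositions~\ref{HH finite} and \ref{rank}, all matrices $(\langle\mc E_b,\pi M_a\rangle)$ have rank at most some fixed $\rho$. So the functionals $\langle\mc E,-\rangle$ span a $\mb Q$-vector space of finite dimension $m\leq\rho$. Choose $\mc E_1,\dots,\mc E_m$ whose functionals form a basis. They embed $\Knum(A)$ in $\mb Z^m$, and hence $\Knum(A)$ is free of finite rank.

The polarization and its inverse preserve perfect complexes, so the polarization induces an automorphism $\sigma$ of $\Knum(A)$. By the claim, the coordinates of $\sigma^nx$ in $\mb Z^m$ are subexponential for every $x\in\Knum(A)$. Thus all complex eigenvalues of $\sigma$ have absolute value at most $1$. Since $\sigma$ is given by an invertible integer matrix, Kronecker's theorem shows that they are roots of unity. Therefore $(\sigma^e-1)^r=0$ for some $e,r\geq1$, and (4) is proved.

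We have $P_M(n)=\langle\mc A,\sigma^n[\pi M]\rangle$. By (4), the $r$th difference of this function with step $e$ vanishes on $\mb Z$. Together with \eqref{serre} and the finiteness of $\cd(A\Proj)$, this gives (3). Now (1) follows from (3), and (2) follows from Lemma~\ref{dimension}.
\end{proof}

Recall that $A$ is \emph{Artin--Schelter Gorenstein} of dimension $d$ and index $\ell$ if, on each side, $A$ has injective dimension $d$, $\uExt^i(k,A)=0$ for $i\neq d$, and $\uExt^d(k,A)\cong k(\ell)$.

\begin{corollary}\label{gorenstein}
Let $A$ be a noetherian Artin--Schelter Gorenstein algebra of dimension $d$ and index $\ell$ over any field. Then $h_A(t)$ is a rational function, and
\[
h_A(t^{-1})=(-1)^dt^{\ell}h_A(t).
\]
Moreover, $\GK A$ is a finite integer congruent to $d$ modulo $2$.
\end{corollary}
\begin{proof}
The algebra $A$ satisfies $\chi$ and has finite cohomological dimension \cite[\S4]{YZ}, so Theorem~\ref{main redux} applies. The comparison between $\coH^i$ and $R^i\tau$ in \cite[Proposition 7.2]{AZ} gives
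\[
\dim_kA_n-P_A(n)=\sum_i(-1)^i\dim_kR^i\tau(A)_n\qquad(n\in\mb Z).
\]
Filtering the modules $A/A_{\geq j}$ by degree, we see that $R^i\tau(A)=0$ for $i\neq d$ and that $\dim_kR^d\tau(A)_n=\dim_kA_{-n-\ell}$. Hence there is an identity of formal series
\[
h_A(t)-\sum_{n\in\mb Z}P_A(n)t^n=(-1)^dt^{-\ell}h_A(t^{-1}).
\]
Multiplication by $(1-t^e)^r$ kills the middle sum, by Theorem~\ref{main redux}(3). This gives the functional equation. If $h_A$ has a pole of order $g=\GK A$ at $t=1$, then comparing leading terms there gives $(-1)^g=(-1)^d$.
\end{proof}

We end with two remarks on the scope of these results.

\begin{remark}
Let $T$ be one of the idealizer rings in the main theorem of \cite{Ro}. Its two projective schemes are given by the category of quasi-coherent sheaves on a projective space, with the structure sheaf or the ideal sheaf of a point as distinguished object. So both $T$ and $T^{op}$ satisfy Hypothesis~\ref{proper}, although neither satisfies $\chi$. The hypothesis is therefore strictly weaker than that of Theorem~\ref{main}. It is not automatic, since the na\"ive blowups of \cite{KRS} have $\dim_k\coH^1(\mc A)=\infty$.
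\end{remark}

\begin{remark}
We have not settled whether every noetherian connected graded algebra has finite GK-dimension, nor whether Theorem~\ref{second} holds in positive characteristic. By Theorem~\ref{main}, a noetherian algebra of infinite GK-dimension, or with irrational Hilbert series, must on each side either fail $\chi$ or have infinite cohomological dimension. Whether the latter can happen is a question of Stafford and Van den Bergh \cite[p.~194]{SV}; Sierra \cite{Si} has given an example which is noetherian on one side only.
\end{remark}

\begin{thebibliography}{AMN}

\bibitem[AMN]{AMN} B.~Antieau, A.~Mathew, and T.~Nikolaus, \emph{On the Blumberg--Mandell K\"unneth theorem for TP}, Selecta Math. (N.S.) \textbf{24} (2018), 4555--4576.

\bibitem[AV]{AV} M.~Artin and M.~Van den Bergh, \emph{Twisted homogeneous coordinate rings}, J. Algebra \textbf{133} (1990), 249--271.

\bibitem[AZ]{AZ} M.~Artin and J.~J. Zhang, \emph{Noncommutative projective schemes}, Adv. Math. \textbf{109} (1994), 228--287.

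\bibitem[BGT]{BGT} A.~J. Blumberg, D.~Gepner, and G.~Tabuada, \emph{Uniqueness of the multiplicative cyclotomic trace}, Adv. Math. \textbf{260} (2014), 191--232.

\bibitem[BM]{BM} A.~J. Blumberg and M.~A. Mandell, \emph{Localization theorems in topological Hochschild homology and topological cyclic homology}, Geom. Topol. \textbf{16} (2012), 1053--1120.

\bibitem[BV]{BV} A.~Bondal and M.~Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. \textbf{3} (2003), 1--36.

\bibitem[DM]{DM} B.~I. Dundas and M.~Morrow, \emph{Finite generation and continuity of topological Hochschild and cyclic homology}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{50} (2017), 201--238.

\bibitem[HM]{HM} L.~Hesselholt and I.~Madsen, \emph{On the $K$-theory of finite algebras over Witt vectors of perfect fields}, Topology \textbf{36} (1997), 29--101.

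\bibitem[JZ]{JZ} P.~J{\o}rgensen and J.~J. Zhang, \emph{Gourmet's guide to Gorensteinness}, Adv. Math. \textbf{151} (2000), 313--345.

\bibitem[Ke]{Ke} D.~S. Keeler, \emph{Criteria for $\sigma$-ampleness}, J. Amer. Math. Soc. \textbf{13} (2000), 517--532.

\bibitem[KRS]{KRS} D.~S. Keeler, D.~Rogalski, and J.~T. Stafford, \emph{Na\"ive noncommutative blowing up}, Duke Math. J. \textbf{126} (2005), 491--546.

\bibitem[Kel]{Kel} B.~Keller, \emph{On differential graded categories}, International Congress of Mathematicians, Vol.~II, Eur. Math. Soc., Z\"urich, 2006, pp.~151--190.

\bibitem[KL]{KL} G.~R. Krause and T.~H. Lenagan, \emph{Growth of algebras and Gelfand--Kirillov dimension}, revised ed., Grad. Stud. Math., vol.~22, Amer. Math. Soc., Providence, RI, 2000.

\bibitem[Mi]{Mi} J.~W. Milnor, \emph{Infinite cyclic coverings}, Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, Boston, 1968, pp.~115--133.

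\bibitem[Ro]{Ro} D.~Rogalski, \emph{Idealizer rings and noncommutative projective geometry}, J. Algebra \textbf{279} (2004), 791--809.

\bibitem[Si]{Si} S.~J. Sierra, \emph{Geometric idealizer rings}, Trans. Amer. Math. Soc. \textbf{363} (2011), 457--500.

\bibitem[SV]{SV} J.~T. Stafford and M.~Van den Bergh, \emph{Noncommutative curves and noncommutative surfaces}, Bull. Amer. Math. Soc. (N.S.) \textbf{38} (2001), 171--216.

\bibitem[SZ]{SZ} D.~R. Stephenson and J.~J. Zhang, \emph{Growth of graded noetherian rings}, Proc. Amer. Math. Soc. \textbf{125} (1997), 1593--1605.

\bibitem[Ta]{Ta} G.~Tabuada, \emph{Finite generation of the numerical Grothendieck group}, arXiv:1704.06252.

\bibitem[VdB]{VdB} M.~Van den Bergh, \emph{Existence theorems for dualizing complexes over non-commutative graded and filtered rings}, J. Algebra \textbf{195} (1997), 662--679.

\bibitem[Ye]{Ye} A.~Yekutieli, \emph{Dualizing complexes over noncommutative graded algebras}, J. Algebra \textbf{153} (1992), 41--84.

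\bibitem[YZ]{YZ} A.~Yekutieli and J.~J. Zhang, \emph{Serre duality for noncommutative projective schemes}, Proc. Amer. Math. Soc. \textbf{125} (1997), 697--707.

\end{thebibliography}
\end{document}
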